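\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsthm,amsmath,amssymb,enumitem}
\usepackage[numbers]{natbib}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}

\newcommand{\N}{\mathrm{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Reg}{\mathrm{Reg}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\F}{\mathrm{F}}
\newcommand{\spn}{\mathrm{sp}}

\title{Bayesian adaptation to an unknown link\\ in high-dimensional single-index models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask whether the optimal risk in a single-index model can be attained when the conditional law of the response given the index is unknown. The covariates and the coefficients are Gaussian, and the sample size is at most proportional to the dimension $p$, so the optimal risk is of constant order. For binary responses, one posterior mean is shown to come within $O(p^{-1/2}\log^2p)$ of the Bayes risk of an oracle who knows the link. The bound is uniform over all measurable links and holds at every sample size, including those at which the oracle has a phase transition. For continuous responses whose root density is $\beta$-H\"older in the response and only measurable in the index, uniform adaptation is possible if and only if $\beta>1/2$. For $1/2<\beta\le1$ the minimax excess risk is $p^{1/(2\beta+1)-1/2}$ up to a logarithmic factor. A bound for prediction is also obtained.
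\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

A procedure is called adaptive if it performs as well as the best procedure that knows the nuisance parameter. In regression with a fixed number of covariates, adaptation and semiparametric efficiency have been understood for decades; see \citet{stein}, \citet{bickel}, and, for binary responses, \citet{klein}. That theory rests on consistent estimation of the coefficients. When their number is proportional to the sample size, consistency is lost, maximum likelihood no longer behaves classically \citep{sur}, and the best M-estimator depends on the error density in a new way \citep{bean}. For Gaussian covariates and a \emph{known} conditional law of the response, \citet{barbier} determined the limiting Bayes risk and located its phase transitions.

Less is known when the conditional law is a nuisance parameter. Least squares methods recover the direction of the coefficients for many unknown links \citep{plan,thrampoulidis}, but they do not aim at the Bayes risk. \citet{bellec} constructed observable corrections to M-estimators in single-index models, and \citet{sawaya} estimated the link by deconvolution. The closest adaptation results that we know of compare with a restricted class of procedures. \citet{koriyama} select the best member of a family of robust M-estimators. \citet{kamilov} learn finitely many parameters within a message passing algorithm, and match the same algorithm run with the true parameters. To our knowledge, it has remained open whether the Bayes risk itself can be reached when the nuisance parameter is infinite-dimensional. The companion question, in which the likelihood is known and the law of the coefficients is not, is discussed by \citet{fan} and is not treated here.

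We consider the model
\begin{align}
\theta\sim\N_p(0,I_p/p),\qquad x_i\sim\N_p(0,I_p),\qquad y_i\mid x_i,\theta\sim\eta(\cdot\mid x_i^T\theta),\qquad i=1,\dots,n,
\label{eq:model}
\end{align}
where $\theta,x_1,\dots,x_n$ are independent, the responses are conditionally independent, and $n/p$ is bounded. The conditional density $\eta$, which we call the channel, is unknown. It absorbs the scale and the sign of $\theta$, so the parameter of interest is $\theta\theta^T$. We put a prior on $\eta$ and compare the posterior mean of $\theta\theta^T$ with that of an oracle who knows $\eta$. We show that the two have asymptotically the same risk without any smoothness of $\eta$ in the index. We also find how much smoothness is needed in the response.

Our strategy resembles the work of \citet{jeong} on sparse regression with nuisance parameters, from which we take the idea of starting with a divergence bound. There, a divergence between the laws of the whole sample is bounded first, using a prior concentration condition in a pseudo-metric suited to the likelihood. A conclusion for the coefficients alone is then recovered by a change of variables whose effect is absorbed by the prior. In the sparse problem both steps take place in shrinking neighborhoods of the truth. No such neighborhoods exist in \eqref{eq:model}, and our two steps take a different form.

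For the first step, we show that the law of the data depends on $\eta$, up to exponentially small errors, only through its convolution with a normal density of \emph{fixed} variance. This happens precisely because $\theta$ cannot be estimated consistently. The class of all binary links then has entropy of order $\log^2p$. For the second step, we use the map $(x_i,\theta)\mapsto(g^Tx_i,g^{-1}\theta)$ for an invertible matrix $g$. It fixes every index, so it never touches $\eta$, and its effect is absorbed by Gaussian densities. Differentiating in $g$ turns a bound on the marginal likelihood ratio into a bound on the excess risk.

\subsection{Single-index models with nuisance parameters}\label{sec:examples}

The following models have the form \eqref{eq:model}. We return to them in Section~\ref{sec:app}.

\begin{example}[Binary responses]\label{ex:binary}
Let $y_i\in\{0,1\}$ with $\PP(y_i=1\mid x_i,\theta)=f(x_i^T\theta)$ for a measurable $f:\R\to[0,1]$. This covers logistic and probit regression with any signal strength, the noiseless perceptron, and links that are discontinuous or not monotone.
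\end{example}

\begin{example}[Categorical responses]\label{ex:cat}
Let $y_i$ take $m$ values, with probabilities that are arbitrary measurable functions of $x_i^T\theta$. Ordinal regression and quantized measurements are special cases.
\end{example}

\begin{example}[Continuous responses]\label{ex:cont}
Let $y_i$ have a Lebesgue density that depends on $x_i^T\theta$ in an unknown way. A leading case is $y_i=g(x_i^T\theta)+\varepsilon_i$, with both $g$ and the error density unknown. The choice $g(s)=s$ is linear regression and $g(s)=s^2$ is phase retrieval.
\end{example}

\subsection{Outline}

Section~\ref{sec:setup} fixes the notation and describes the priors. Section~\ref{sec:marg} studies the marginal likelihood, and Section~\ref{sec:adapt} contains the general theorems on adaptation. Section~\ref{sec:app} treats the three examples and gives the lower bound. The proofs are collected in the Appendix.

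\section{Setup, notation, and priors}\label{sec:setup}

\subsection{Notation}

We write $\|\cdot\|_2$ for the Euclidean norm, and $\|\cdot\|_\spn$ and $\|\cdot\|_\F$ for the spectral and Frobenius norms. The matrix $X$ has rows $x_i^T$, and $D_j=(x_i,y_i)_{i\le j}$, with $D=D_n$. The symbol $\pi$ denotes both the law and the density of $\theta$, and $\phi_\tau$ is the $\N(0,\tau^2)$ density. Covering numbers $N(\epsilon,\mathcal F,d)$ use centers in $\mathcal F$.

The responses take values in a probability space $(\mathcal Y,\nu)$. A channel is a jointly measurable function $\eta(y\mid s)$ that is a $\nu$-density in $y$ for each $s\in\R$. Fix constants $A,B\ge1$ and let
\[
\cH=\{\eta:\eta(y\mid s)\le Be^{|s|}\text{ for all }y,s\}.
\]
Unless stated otherwise, constants and the relations $\lesssim$, $\gtrsim$, $\asymp$ depend only on $A$ and $B$, and $p$ is assumed to exceed such a constant.

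Let $P_\eta$ be the law of $D$ under \eqref{eq:model}. Relative to the product of the Gaussian law of $X$ and $\nu^n$, it has density
\[
q_\eta(D)=\int\Lambda_\eta(\theta)\,\pi(d\theta),\qquad \Lambda_\eta(\theta)=\prod_{i=1}^n\eta(y_i\mid x_i^T\theta).
\]
The true channel is $\eta_0$. We put $q_0=q_{\eta_0}$, and write $\PP_0$ and $\E_0$ for the joint law of $(\theta,D)$ and its expectation. The oracle estimator is $M_0=\E_0(\theta\theta^T\mid D)$. The regret of an estimator $M$ is
\begin{align}
\Reg(M,\eta_0)=\E_0\|M-\theta\theta^T\|_\F^2-\E_0\|M_0-\theta\theta^T\|_\F^2=\E_0\|M-M_0\|_\F^2 .
\label{eq:regret}
\end{align}
Given a prior $\Pi$ on $\eta$, independent of $\theta$, we set $q_\Pi=\int q_\eta\,\Pi(d\eta)$. We write $\E_\Pi$ for expectation in the resulting hierarchical model, and $\hat M=\E_\Pi(\theta\theta^T\mid D)$ for the posterior mean.

\subsection{Priors for the channel}\label{sec:prior}

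For $\tau>0$, define the pseudo-metric
\[
d_\tau(\eta,\eta')=\sup_{y,s}\,e^{-s^2/32}\left|\int\{\eta(y\mid t)-\eta'(y\mid t)\}\phi_\tau(s-t)\,dt\right|.
\]
We write $d=d_\tau$ for the constant $\tau$ supplied by Theorem~\ref{thm:smooth}.

Suppose that $\mathcal Y$ is partitioned into $m$ cells of equal $\nu$-measure. Let $\cH_m$ consist of the channels in $\cH$ that are constant in $y$ on each cell. Averaging $\eta_0$ over the cells gives a channel $\bar\eta_0$, which lies in $\cH_m$ if $\eta_0\in\cH$. The \emph{net prior} $\Pi_m$ is uniform on a minimal $p^{-6}$-net of $(\cH_m,d)$, augmented by the constant channel $1$. Priors on nets are a classical device \citep{ggv}. For binary responses we use instead an explicit prior that does not depend on $n$ or $p$.

\section{The marginal likelihood}\label{sec:marg}

The class $\cH_m$ is not totally bounded in the Hellinger distance when $m\ge2$, so the usual prior concentration condition cannot hold uniformly over it. The first theorem shows that the much weaker pseudo-metric $d$ is enough.

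\begin{theorem}[Smoothing]\label{thm:smooth}
There exist constants $\tau\in(0,1]$ and $c>0$ such that the following hold whenever $n\le Ap$.
\begin{enumerate}[label={\rm(\alph*)}]
\item For all $\eta,\eta'\in\cH$, we have $\|P_\eta-P_{\eta'}\|_{\rm TV}\lesssim p\,d_\tau(\eta,\eta')+e^{-cp}$.
\item For all $m$ and $0<\epsilon\le1/2$, we have $\log N(\epsilon,\cH_m,d_\tau)\lesssim m\log^2(1/\epsilon)$.
\end{enumerate}
\end{theorem}

Part (a) is in the spirit of the cavity method \citep{talagrand}, which treats a left-out index as approximately Gaussian. We prove no Gaussian approximation, and we do not need the overlap of two posterior draws to concentrate. It is enough that the two draws are not nearly collinear. Part (b) is the familiar entropy bound for Gaussian convolutions; compare \citet{gv}.

The remaining results use the following conditions, for some partition into $m$ cells and some $\kappa\ge1$. Both may depend on $p$.
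\begin{enumerate}[label=(C\arabic*),leftmargin=3\parindent]
\item\label{C1} $n\le Ap$, $\eta_0\in\cH$, and $\Pi(\cH)=1$.
\item\label{C2} For every $s\in\R$, with the convention $0/0=0$,
\[
\int\frac{\{\eta_0(y\mid s)-\bar\eta_0(y\mid s)\}^2}{\bar\eta_0(y\mid s)}\,\nu(dy)\le\frac{\kappa}{p}\,e^{2|s|}.
\]
\item\label{C3} $\Pi\{\eta\in\cH_m:d(\eta,\bar\eta_0)\le p^{-6}\}\ge e^{-\kappa}$ and $\Pi\{\eta:\inf\eta\ge1/2\}\ge e^{-\kappa}$.
\end{enumerate}
Condition \ref{C2} limits the information lost by grouping the responses. It is automatic when $\mathcal Y$ is finite and the cells are its points. The first part of \ref{C3} is a prior concentration condition, and the second part only provides a crude lower bound on $q_\Pi$. By Theorem~\ref{thm:smooth}(b), the net prior satisfies \ref{C3} with $\kappa\asymp m\log^2p$ for every $\eta_0\in\cH$.

\begin{theorem}[Marginal likelihood ratio]\label{thm:marg}
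Under {\rm\ref{C1}--\ref{C3}}, we have $\E_0\log^2(q_0/q_\Pi)\lesssim\kappa^2$.
\end{theorem}

\section{Adaptive estimation and prediction}\label{sec:adapt}

\subsection{Recovery of the oracle risk}

Theorem~\ref{thm:marg} concerns only the laws of the data. It allows $q_0$ and $q_\Pi$ to be asymptotically singular, and it does not say that the two posteriors of $\theta$ are close. The next theorem recovers the required comparison.

\begin{theorem}[Adaptive estimation]\label{thm:adapt}
Under {\rm\ref{C1}--\ref{C3}},
\[
\Reg(\hat M,\eta_0)\lesssim\frac{\kappa}{\sqrt p}+\frac{\kappa^2}{p}.
\]
\end{theorem}

The oracle risk is at most $1+2/p$, and it is bounded away from zero by Lemma~\ref{lem:overlap}. Hence the ratio of the two risks tends to one if $\kappa=o(\sqrt p)$. Writing $\kappa=p\epsilon^2$, this reads $\epsilon=o(p^{-1/4})$, the rate often required of a nuisance parameter in semiparametric theory. Theorem~\ref{thm:cont} shows that here the exponent cannot be improved.

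The proof expresses $\hat M$ as a logarithmic derivative of $q_\Pi$ along linear transformations of the design. This plays the part that Tweedie's formula plays in the normal means problem, where regret is also bounded through a distance between marginal densities \citep{jiang,chenwu}. The integration by parts that follows is analogous to the de Bruijn identity for mismatched estimation \citep{verdu}.

\begin{corollary}[Direction]\label{cor:dir}
Suppose that {\rm\ref{C1}--\ref{C3}} hold with $\kappa\le\sqrt p$, and let $\hat v$ be a leading unit eigenvector of $\hat M$. For every unit vector $v$ that is a function of $D$ and $\eta_0$,
\[
\E_0(\hat v^T\theta)^2\ge\E_0(v^T\theta)^2-C\kappa^{1/2}p^{-1/4}.
\]
\end{corollary}

\begin{remark}
The estimator $\hat M$ is orthogonally equivariant, so its risk at a fixed $\theta$ depends only on $r=\|\theta\|_2$. Theorem~\ref{thm:adapt} therefore has a frequentist reading. Maximize the risk over the direction of $\theta$, and average only over $r$, which is $1+O_P(p^{-1/2})$. By this criterion, no estimator that knows $\eta_0$ improves on $\hat M$ by more than the bound in the theorem.
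\end{remark}

\subsection{Prediction}

Let $q_0(y\mid x,D_j)$ and $q_\Pi(y\mid x,D_j)$ be the predictive densities for a new pair $(x,y)$. The smallest logarithmic risk available from $j$ observations is $L_j=-\E_0\log q_0(y\mid x,D_j)$. Following the averaging device of \citet{yang}, define for $1\le l\le n$
\[
\hat q_l(y\mid x)=\frac1l\sum_{j=n-l}^{n-1}q_\Pi(y\mid x,D_j).
\]

\begin{theorem}[Prediction]\label{thm:pred}
Under {\rm\ref{C1}--\ref{C3}}, we have $-\E_0\log\hat q_l(y\mid x)\le L_{n-l}+C\kappa/l$.
\end{theorem}

Thus any number of extra observations that is of larger order than $\kappa$ compensates for not knowing the channel. This does not require $\kappa=o(\sqrt p)$.

\section{Applications}\label{sec:app}

\subsection{Binary responses}

In Example~\ref{ex:binary}, take $\nu$ uniform, $m=B=2$, and $\eta(1\mid s)=2f(s)$. We put the following prior on $f$. Draw $J$ with $\Pi(J=j)=2^{-j-1}$ for $j\ge0$, and draw $J$ independent standard normal knots. On the $J+1$ resulting intervals, let $f$ take independent values that are uniform on $[0,1]$.

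\begin{theorem}\label{thm:binary}
Let $n\le Ap$ and let the true link $f_0:\R\to[0,1]$ be any measurable function. The following hold with constants depending only on $A$.
\begin{enumerate}[label={\rm(\alph*)}]
\item $\Reg(\hat M,\eta_0)\lesssim p^{-1/2}\log^2p$.
\item $-\E_0\log\hat q_l(y\mid x)\le L_{n-l}+Cl^{-1}\log^2p$ for $1\le l\le n$.
\item There is a link with values in $\{0,1\}$ and $O(\log p)$ jumps under which the law of $D$ is within $O(p^{-5})$ of $P_{\eta_0}$ in total variation.
\end{enumerate}
\end{theorem}

By (c), the data do not even reveal whether the labels are noisy. The link cannot be estimated in $L_2$ uniformly over this class, and yet not knowing it has no first-order cost. We do not know whether the rate in (a) is sharp.

\begin{remark}
It matters that $\theta$ has a diffuse law. Suppose instead that $\theta$ is uniform on $\{\pm p^{-1/2}\}^p$, and let $n=2p$. Let $f$ take independent fair values in $\{0,1\}$ on consecutive intervals of length $w$. As $w\to0$ with $p$ fixed, the indices of all observations under all candidates fall in distinct intervals with probability tending to one. The data then become independent of $\theta$ for someone who does not know $f$. For the oracle, each wrong candidate fits the labels with limiting probability $2^{-2p}$, so $\theta$ is recovered with limiting probability at least $1-2^{-p}$.
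\end{remark}

\subsection{Categorical responses}

In Example~\ref{ex:cat}, take $\nu$ uniform and $B=m$, so that $\cH=\cH_m$ contains every channel. Condition \ref{C2} is automatic and the net prior satisfies \ref{C3}. This gives the following.

\begin{corollary}
With the prior $\Pi_m$, assertions {\rm(a)} and {\rm(b)} of Theorem~\ref{thm:binary} hold for every channel with $m$ categories. The constants depend only on $A$ and $m$.
\end{corollary}

\subsection{Continuous responses}

For Example~\ref{ex:cont}, let $\mathcal Y=[0,1]$ with Lebesgue measure, and use cells of equal length. For $0<\beta\le1$, define
\[
\cH^\beta=\Big\{\eta\in\cH:\big|\sqrt{\eta(y\mid s)}-\sqrt{\eta(y'\mid s)}\big|\le Be^{|s|}|y-y'|^\beta\text{ for all }y,y',s\Big\}.
\]
We use the prior $\Pi\propto\sum_{m\ge1}m^{-2}\Pi_m$, which does not depend on $\beta$.

Real responses can be mapped to $[0,1]$ by the Cauchy distribution function. Consider $y=g(s)+\varepsilon$, where $g$ is measurable with polynomial growth. Suppose that the error density $\psi$ satisfies $\sqrt{\psi(t)}\le C(1+|t|)^{-2}$ and $|(\sqrt\psi)'(t)|\le C(1+|t|)^{-3}$. The transformed root density is a multiple of $\{(1+y^2)\psi(y-g(s))\}^{1/2}$, and its derivative in the new variable is $O((1+|g(s)|)^3)$. This model therefore belongs to $\cH^1$ for $B$ large enough.

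\begin{theorem}\label{thm:cont}
Let $0<\beta\le1$ and $\kappa_\beta=p^{1/(2\beta+1)}(\log p)^{4\beta/(2\beta+1)}$.
\begin{enumerate}[label={\rm(\alph*)}]
\item If $n\le Ap$ and $\eta_0\in\cH^\beta$, then Theorems~\ref{thm:adapt} and \ref{thm:pred} hold with $\kappa\asymp\kappa_\beta$. In particular, if $\beta>1/2$, then for all large $p$,
\[
\max_{n\le Ap}\ \sup_{\eta_0\in\cH^\beta}\Reg(\hat M,\eta_0)\lesssim p^{\frac1{2\beta+1}-\frac12}(\log p)^{\frac{4\beta}{2\beta+1}}\to0 .
\]
\item There are absolute constants $A_0,B_0,c>0$ with the following property. If $B\ge B_0$, then for every large $p$ there is an $n$ with $p\le n\le A_0p$ such that
\[
\inf_M\sup_{\eta_0\in\cH^\beta}\Reg(M,\eta_0)\ge c\min\big\{1,\ p^{\frac1{2\beta+1}-\frac12}\big\},
\]
where the infimum is over all estimators.
\end{enumerate}
\end{theorem}

For $A\ge A_0$ and $B\ge B_0$, the regret can therefore vanish uniformly over $\cH^\beta$ and $n\le Ap$ if and only if $\beta>1/2$. The sample size in (b) lies at a phase transition of the oracle. The loss may be much smaller at other sample sizes. All our results concern statistical risk, and we make no claim that $\hat M$ can be computed in polynomial time.

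\appendix

\section{Proofs for the main results}

We use two standard facts. A $j\times p$ standard Gaussian matrix has spectral norm at most $\sqrt j+2\sqrt p$ with probability at least $1-e^{-p/2}$. Also, $\PP(\chi_k^2\le tk)\le(et)^{k/2}$ for $t>0$.

\subsection{Proof of Theorem~\ref{thm:smooth}}

We begin by showing that two posterior draws are well separated.

\begin{lemma}\label{lem:overlap}
Consider \eqref{eq:model} with $j\le Ap$ observations, each having its own known channel in $\cH$. Let $\theta'$ be a posterior draw, conditionally independent of $\theta$ given the data, and let $\Gamma$ be the $2\times2$ Gram matrix of $(\theta,\theta')$. There are constants $\tau\in(0,1]$ and $c>0$ such that, with probability at least $1-e^{-cp}$,
\[
\|\theta\|_2\le2,\qquad\|\theta'\|_2\le2,\qquad\Gamma\succeq\tau^2I_2 .
\]
\end{lemma}

\begin{proof}
Both $\theta$ and $\theta'$ have law $\pi$. Outside an event of exponentially small probability, their norms lie in $[1/2,2]$ and $\|X\|_\spn\le(\sqrt A+2)\sqrt p$. Let $\Lambda$ be the likelihood and $q=\int\Lambda\,d\pi$. For such $X$ and for $\|\theta'\|_2\le2$,
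\[
\Lambda(\theta')\le B^j\exp\big(\sqrt j\,\|X\theta'\|_2\big)\le e^{C_1p}.
\]
Let $S(\theta)$ be the set of $\theta'$ with $\|\theta'\|_2\le2$ whose distance from the line $\R\theta$ is at most $\delta$. Then $\pi(S(\theta))\le\PP(\chi^2_{p-1}\le\delta^2p)\le(2e\delta^2)^{(p-1)/2}$. Hence, for $X$ as above,
\[
\PP(\theta'\in S(\theta)\mid X)=\int_{\{q>0\}}\int\frac{\Lambda(\theta)}{q}\int_{S(\theta)}\Lambda(\theta')\,\pi(d\theta')\,\pi(d\theta)\,d\nu^j\le e^{C_1p}(2e\delta^2)^{(p-1)/2}.
\]
This is at most $e^{-p}$ if $\delta$ is a small enough constant. On the remaining event, $\det\Gamma\ge\delta^2/4$ and $\tr\,\Gamma\le8$. We may take $\tau^2=\delta^2/32$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
(a) Replace $\eta$ by $\eta'$ one observation at a time, as in Lindeberg's method. Two consecutive models give the same law to $\theta$ and the other $n-1$ observations. Let $\mu$ be the posterior of $\theta$ given those observations, and put $h_y=\eta(y\mid\cdot)-\eta'(y\mid\cdot)$. With $x$ a standard Gaussian vector independent of $\mu$, the $L_1$-distance between the two models is
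\[
\int\E\left|\int h_y(x^T\theta)\,\mu(d\theta)\right|\nu(dy)\le\sup_y\big\{\E\,h_y(x^T\theta)h_y(x^T\theta')\big\}^{1/2}.
\]
Here $(\theta,\theta')$ is as in Lemma~\ref{lem:overlap} and is independent of $x$.

Condition on $(\theta,\theta')$ in the event of that lemma. Then $(x^T\theta,x^T\theta')$ has the law of $(S+\tau Z,S'+\tau Z')$, where $(S,S')\sim\N_2(0,\Gamma-\tau^2I_2)$ and $Z,Z'$ are independent standard normal variables. The variances of $S$ and $S'$ are at most 4. The conditional expectation is therefore
\[
\E\,(h_y*\phi_\tau)(S)\,(h_y*\phi_\tau)(S')\le d_\tau^2(\eta,\eta')\,\E e^{(S^2+S'^2)/32}\le\sqrt2\,d_\tau^2(\eta,\eta').
\]
Off that event, the conditional expectation is at most $2B^2\exp(\|\theta\|_2^2+\|\theta'\|_2^2)$, which has a bounded second moment. By the Cauchy--Schwarz inequality, this part is exponentially small. Summing over the $n$ replacements proves (a).

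(b) It suffices to treat one cell. If $|h(t)|\le Be^{|t|}$, then $H=h*\phi_\tau$ extends to an entire function with $|H(a+ib)|\lesssim\exp\{|a|+b^2/(2\tau^2)\}$. Choose $T\asymp\sqrt{\log(1/\epsilon)}$ so that $e^{-s^2/32}|H(s)|\le\epsilon/4$ for real $|s|>T$.

On the circle $|z|=2T$ we have $|H(z)|\le\epsilon^{-C}$. By Cauchy's inequality, $H(s)=\sum_{k\ge0}c_k(s/T)^k$ with $|c_k|\le2^{-k}\epsilon^{-C}$. For a suitable $L\asymp\log(1/\epsilon)$, the terms with $k\ge L$ contribute at most $\epsilon/4$ on $[-T,T]$. Group the functions according to the intervals of length $\epsilon/(2L)$ that contain $c_0,\dots,c_{L-1}$. Each group has diameter at most $\epsilon$ in the weighted supremum norm. The logarithm of the number of groups is $O(\log^2(1/\epsilon))$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:marg}}

\begin{proof}
Let $u=\log(q_0/q_\Pi)$ and $\bar q=q_{\bar\eta_0}$, and let $\|\cdot\|$ denote the norm of $L_2(\PP_0)$. We use repeatedly that $\E_0e^W\le1$ implies $\|W_+\|\le\sqrt2$. In particular $\|u_-\|\le\sqrt2$. For the positive part, write $u=u_1+u_2$, where $u_1=\log(q_0/\bar q)$ and $u_2=\log(\bar q/q_\Pi)$.

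Put $U=\log\{\Lambda_{\eta_0}(\theta)/\Lambda_{\bar\eta_0}(\theta)\}$ and $W=(\kappa/p)\sum_ie^{2|x_i^T\theta|}$. Integrating first over $\theta$ gives $\E_0e^{u_1-U}\le1$. By \ref{C2},
\[
\E_0(e^U\mid X,\theta)=\prod_{i=1}^n\int\frac{\eta_0^2(y\mid x_i^T\theta)}{\bar\eta_0(y\mid x_i^T\theta)}\,\nu(dy)\le e^W.
\]
Hence $\|(u_1)_+\|\le2\sqrt2+\|W\|\lesssim\kappa$.

Next, let $q'$ be the $\Pi$-average of $q_\eta$ over the first set in \ref{C3}. Then $q_\Pi\ge e^{-\kappa}q'$. By Theorem~\ref{thm:smooth}(a) and convexity, the total variation distance between $q'$ and $\bar q$ is $O(p^{-5})$. The event $\mathcal E=\{\bar q>2q'\}$ thus has probability $O(p^{-5})$ under $\bar\eta_0$. It depends only on $X$ and on the cells containing the responses, and these have the same law under $\eta_0$ and $\bar\eta_0$. So $\PP_0(\mathcal E)\lesssim p^{-5}$. Off $\mathcal E$ we have $u_2\le\kappa+\log2$.

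On $\mathcal E$ we use crude bounds. Since $\sum_i|x_i^T\theta|\le\sqrt n\|X\|_\spn\|\theta\|_2$, conditions \ref{C1} and \ref{C3} give
\begin{align}
\sup_{\eta\in\cH}\Lambda_\eta(\theta)\le B^n\exp\big(A\|X\|_\spn^2+p\|\theta\|_2^2/4\big),\qquad q_\Pi\ge2^{-n}e^{-\kappa}.
\label{eq:crude}
\end{align}
Thus $u_2\le\kappa+C(p+\|X\|_\spn^2)$ everywhere. H\"older's inequality yields $\|(u_2)_+\|\lesssim\kappa+p\,\PP_0(\mathcal E)^{1/4}\lesssim\kappa$.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:adapt}--\ref{thm:pred} and Corollary~\ref{cor:dir}}

The next lemma is an exact formula for the regret. It involves no derivative of any channel.

\begin{lemma}\label{lem:identity}
Assume {\rm\ref{C1}} and {\rm\ref{C3}}. Let $u=\log(q_0/q_\Pi)$, $\xi=p\|\theta\|_2^2$, $\zeta=\|X\theta\|_2^2/\|\theta\|_2^2$, and
\[
T=\xi(\xi-p)-\xi(\zeta-n)-3\xi+p+(\|X\|_\F^2-np).
\]
Then
\[
p^2\,\E_0\|\hat M-M_0\|_\F^2=\E_0\{\E_\Pi(T\mid D)\}-\E_0(uT).
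\]
\end{lemma}

\begin{proof}
For a $p\times p$ matrix $G$ and a function $h$ of the data, let $V_Gh$ be the derivative of $h(Xe^{tG},y_1,\dots,y_n)$ at $t=0$. Let $q$ be either $q_0$ or $q_\Pi$, and let $\E_q$ be the corresponding expectation. In both cases $q=\int\Psi(X\theta)\pi(\theta)\,d\theta$ for a measurable $\Psi$ that also depends on the responses. A change of variables gives
\[
q(Xe^{tG})=\int\Psi(X\theta)\,\pi(e^{-tG}\theta)\,e^{-t\,\tr G}\,d\theta .
\]
By \eqref{eq:crude}, this is smooth near $t=0$, and hence along the whole orbit. It is either positive for all $t$ or zero for all $t$. Differentiating,
\begin{align}
\frac{V_Gq}{q}=\E_q(b_G\mid D),\qquad\frac{V_G^2q}{q}=\E_q(b_G^2-c_G\mid D),
\label{eq:tweedie}
\end{align}
where $b_G=p\,\theta^TG\theta-\tr G$ and $c_G=p(\|G\theta\|_2^2+\theta^TG^2\theta)$.

Let $\int$ denote integration against the Gaussian law of $X$ and $\nu^n$. The same change of variables in the density of $X$ gives
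\begin{align}
\int V_Gh=\int a_Gh,\qquad a_G=\tr\{(X^TX-nI_p)G\},
\label{eq:ibp}
\end{align}
whenever $h$ is smooth along orbits and $h$, $V_Gh$ and $a_Gh$ are integrable. Indeed, if $h$ vanishes for large $\|X\|_\F$, integrate the identity $h(Xe^{tG})-h(X)=\int_0^tV_Gh(Xe^{rG})\,dr$, divide by $t$, and let $t\to0$. In general, multiply $h$ by a smooth cutoff $\chi(\|X\|_\F^2/R)$. Its $V_G$-derivative is bounded uniformly in $R$ and tends to zero pointwise as $R\to\infty$.

We apply \eqref{eq:ibp} to $h=uV_Gq_0$ and to $h=q_0V_G\log q_\Pi$, both taken to be zero where $q_0=0$. To check integrability, note that for fixed $n$, $p$ and $\kappa$, \eqref{eq:crude} bounds $u_+$ and $\log\E_\Pi(e^{p\|\theta\|_2^2/8}\mid D)$ by a multiple of $1+\|X\|_\spn^2$. Also, $u_-$ has exponential tails. Hence $u$, $a_G$ and all quantities in \eqref{eq:tweedie} have moments of every order under $\PP_0$. The two applications give
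\begin{align*}
\E_0(V_Gu\cdot V_G\log q_0)&=-\E_0\{u\,(V_G^2q_0-a_GV_Gq_0)/q_0\},\\
\E_0(V_Gu\cdot V_G\log q_\Pi)&=-\E_0\{(V_G^2q_\Pi-a_GV_Gq_\Pi)/q_\Pi\}.
\end{align*}
Subtract the second line from the first, and sum over the $p^2$ matrix units $G$. By \eqref{eq:tweedie}, the left side becomes $\E_0\sum_G(V_Gu)^2=p^2\E_0\|M_0-\hat M\|_\F^2$. For the right side, we compute
\[
\sum_Gb_G^2=\xi^2-2\xi+p,\qquad\sum_Gc_G=(p+1)\xi,\qquad\sum_Ga_Gb_G=\xi(\zeta-n)-(\|X\|_\F^2-np).
\]
Thus $\sum_G(b_G^2-c_G-a_Gb_G)=T$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:adapt}]
The pair $(X,\theta)$ has the same law in the true and in the hierarchical model. The variables $\xi$, $\zeta$ and $\|X\|_\F^2$ are chi-squared with $p$, $n$ and $np$ degrees of freedom. Since $n\le Ap$, the variable
\[
Z=1+\frac{|\xi-p|+|\zeta-n|}{\sqrt p}+\frac{|\|X\|_\F^2-np|}{p}
\]
satisfies $\E e^{cZ}\lesssim1$ for some $c>0$. Moreover, $|T|\lesssim p^{3/2}Z+pZ^2$. Theorem~\ref{thm:marg} and the Cauchy--Schwarz inequality give $|\E_0(uT)|\lesssim p^{3/2}\kappa$.

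Considering separately the cases $u\ge cZ/2$ and $u<cZ/2$, we have $e^uZ^2\le4c^{-2}e^uu_+^2+e^{cZ/2}Z^2$. Therefore
\[
\E_0\{\E_\Pi(Z^2\mid D)\}=\E_\Pi(e^uZ^2)\lesssim\E_0u_+^2+1\lesssim\kappa^2 .
\]
It follows that $\E_0\{\E_\Pi(|T|\mid D)\}\lesssim p^{3/2}\kappa+p\kappa^2$. Lemma~\ref{lem:identity} and \eqref{eq:regret} complete the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dir}]
Since $v^T\hat Mv\le\hat v^T\hat M\hat v$, we have $v^TM_0v-\hat v^TM_0\hat v\le2\|\hat M-M_0\|_\F$. Take expectations and apply Theorem~\ref{thm:adapt}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pred}]
Let $r_j=\E_0\log\{q_0(y\mid x,D_j)/q_\Pi(y\mid x,D_j)\}\ge0$. By the chain rule and Theorem~\ref{thm:marg}, $\sum_{j=0}^{n-1}r_j=\E_0u\lesssim\kappa$. By convexity, the risk of $\hat q_l$ is at most $l^{-1}\sum_{j=n-l}^{n-1}(L_j+r_j)$. The claim follows because $L_j$ is nonincreasing in $j$.
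\end{proof}

\section{Proofs for the applications}

\subsection{Proof of Theorem~\ref{thm:binary}}

We first construct the link in (c), by the classical argument for the Markov moment problem \citep{krein}. Fix $T>0$ and an integer $L$, and let $I=[-2T,2T]$. As $f$ ranges over the measurable functions from $I$ to $[0,1]$, the vectors $(\int_It^kf(t)\,dt)_{0\le k\le L+1}$ form a compact convex set. Among the functions whose moments of order at most $L$ agree with those of $f_0$, choose $f_1$ to maximize the moment of order $L+1$. Its moment vector is a boundary point. A supporting hyperplane gives a nonzero polynomial $Q$ of degree at most $L+1$ such that $f_1$ maximizes $\int_IQf$. Hence $f_1$ is almost everywhere the indicator of $\{Q>0\}$. Extended by zero outside $I$, it has $J_1\le L+3$ jumps, all in $I$.

Let $\eta_1$ be the corresponding channel. Choose $T\asymp\sqrt{\log p}$ so that $e^{-T^2/32}\le p^{-7}$. Then the values $|s|>T$ contribute $O(p^{-7})$ to $d(\eta_0,\eta_1)$. For $|s|\le T$, so does the integral over $t\notin I$, because $\tau\le1$. For $|s|\le T$ and $t\in I$, we have $(s-t)^2/(2\tau^2)\lesssim\log p$. Truncating the exponential series shows that $\phi_\tau(s-t)$ is within $p^{-8}$ of a polynomial in $t$ of degree at most $L$, for a suitable $L\asymp\log p$. That polynomial integrates to zero against $f_0-f_1$ on $I$. We conclude that $d(\eta_0,\eta_1)\lesssim p^{-7}$, and Theorem~\ref{thm:smooth}(a) gives (c).

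\begin{itemize}[leftmargin=0.4cm]
\item {\it Verification of {\rm\ref{C1}} and {\rm\ref{C2}}}: Every binary channel is bounded by 2, and $\bar\eta_0=\eta_0$.
\item {\it Verification of {\rm\ref{C3}}}: Suppose that $J=J_1$, and that the knots and heights of $f$ are within $p^{-8}$ of those of $f_1$. Then $d(\eta,\eta_1)\lesssim Lp^{-8}$, so $d(\eta,\eta_0)\le p^{-6}$. The standard normal density is at least $p^{-C}$ on $[-2T-1,2T+1]$. This event therefore has prior probability at least $p^{-C'L}\ge\exp(-C''\log^2p)$. The event that $J=0$ and the height lies in $[1/4,3/4]$ has probability $1/4$, and on it $\eta\ge1/2$.
\end{itemize}
The conditions hold with $\kappa\asymp\log^2p$. Theorems~\ref{thm:adapt} and \ref{thm:pred} give (a) and (b). \qed

\subsection{Proof of Theorem~\ref{thm:cont}}

For (a), take $m=\lceil(p/\log^2p)^{1/(2\beta+1)}\rceil$. Condition \ref{C1} holds by assumption.
\begin{itemize}[leftmargin=0.4cm]
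\item {\it Verification of {\rm\ref{C2}}}: On each cell, $\sqrt{\bar\eta_0}$ lies between the extreme values of $\sqrt{\eta_0}$. Hence $(\eta_0-\bar\eta_0)^2\le2B^2e^{2|s|}m^{-2\beta}(\eta_0+\bar\eta_0)$. The integral in \ref{C2} is thus at most $4B^2e^{2|s|}m^{-2\beta}$.
\item {\it Verification of {\rm\ref{C3}}}: By Theorem~\ref{thm:smooth}(b), each atom of $\Pi_m$ has $\Pi$-mass at least $\exp(-Cm\log^2p)$.
\end{itemize}
So the conditions hold with $\kappa\asymp m\log^2p+pm^{-2\beta}\asymp\kappa_\beta$, which proves (a).

For (b), we hide some observations behind a key that only the oracle holds. Take the model with labels $v\in\{\pm1\}$, the Bayes risks $R(j)$, and the integers $j_\pm$ from Lemma~\ref{lem:threshold} below. Put $l=\lfloor p^{1/(2\beta+1)}/44\rfloor$. Cover $[j_-,j_+]$ by consecutive intervals of length $l$, starting from $j_+$. Since $R$ is nonincreasing, there is an $n\in(j_-,j_+]$ with
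\begin{align}
R(n-l)-R(n)\ge c\min(1,l/\sqrt p).
\label{eq:drop}
\end{align}

Let $m=\lceil n^{1/(2\beta+1)}\rceil$ and $\epsilon=m^{-2\beta}$. Split $[0,1/2]$ into two equal intervals $I_{\pm1}$, and split $[1/2,1]$ into $2m$ equal intervals $I_{k,\pm1}$, $k\le m$. For $\sigma\in\{\pm1\}^m$, define a channel $\eta_\sigma$ as follows. First draw the label $v$ given $s$. With probability $1-\epsilon$ select the interval $I_v$. With probability $\epsilon$ draw $k$ uniformly and select $I_{k,\sigma_kv}$. Finally, draw $y$ from the density $30t^2(1-t)^2$ on $[0,1]$, rescaled to the selected interval.

The function $\sqrt{\eta_\sigma(\cdot\mid s)}$ consists of two bumps of bounded height and width $1/4$, and $2m$ bumps of height $O(m^{-\beta})$ and width $1/(4m)$. Each bump is a rescaling of $t(1-t)$ and vanishes at its endpoints. Hence $\eta_\sigma\in\cH^\beta$ if $B$ exceeds an absolute constant.

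An oracle who knows $\sigma$ recovers all labels and learns nothing else about $\theta$, so its risk is $R(n)$. Now let $\sigma$ be uniformly distributed, and let $S$ be the number of values $k$ that are drawn exactly once. Reveal $\sigma_k$ to the statistician for every other $k$. The signs attached to those $S$ observations are then independent fair coins, and the choice of these observations is independent of $\theta$, $X$ and the labels. Every estimator thus has average risk at least $\E R(n-S)$.

Since $1/8\le n\epsilon/m\le1$, we have $\E S=n\epsilon(1-\epsilon/m)^{n-1}\ge m/22$. As $S\le m$, it follows that $\PP(S\ge m/44)\ge1/44$. Finally $l\le m/44$, so the average regret over $\sigma$ is at least $\{R(n-l)-R(n)\}/44$. Together with \eqref{eq:drop}, this proves (b). \qed

\section{Auxiliary results}

The lower bound needs a model whose Bayes risk falls by a constant within $O(\sqrt p)$ observations. We use a cosine link, which was studied for its computational hardness by \citet{song}. Comparing a near and a far part of the posterior is a standard approach to all-or-nothing transitions \citep{reeves}. The point of the lemma is the width of the window.

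\begin{lemma}\label{lem:threshold}
In \eqref{eq:model}, let the responses $v_i\in\{\pm1\}$ have density $1+vh(s)$ with respect to the uniform law, where $h(s)=\frac12\cos(\omega s)$. Let $R(j)$ be the Bayes risk for $\theta\theta^T$ from $j$ observations. There are absolute constants $\omega,A_0,C,c>0$ such that, for all large $p$, there are integers $2p\le j_-<j_+\le A_0p$ with
\[
j_+-j_-\le C\sqrt p,\qquad R(j_-)-R(j_+)\ge c .
\]
\end{lemma}

\begin{proof}
We take $\omega$ to be a large constant and put $\lambda=\log\omega$. Limits are as $p\to\infty$, uniformly in $j$. Let $\Lambda$, $q$ and $\theta'$ be as in Lemma~\ref{lem:overlap}. Relative to $\pi\otimes\pi$ and the reference measure, $(\theta,\theta',D_j)$ has density $\Lambda(\theta)\Lambda(\theta')/q$. Define $\rho=\min(\|\theta'-\theta\|_2,\|\theta'+\theta\|_2)$ and
\[
\mathcal N=\{\theta':\rho\le\|\theta\|_2/(64\omega)\},\qquad\mathcal F=\{\theta':\rho\ge\|\theta\|_2/8,\ \|\theta'\|_2\le4\|\theta\|_2\}.
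\]
The event $\mathcal E=\{1/2\le\|\theta\|_2\le2\}$ has probability tending to one. Bounding the Gaussian density gives $\pi(\rho\le t)\le2(\sqrt e\,t)^p$. On $\mathcal E$ it also gives $\pi(\|\theta'-\theta\|_2\le t)\ge(c_1t)^p$ for $t\le1$, with $c_1$ absolute. For fixed $\theta$ and $\theta'$,
\begin{align}
\E\,h(x^T\theta)h(x^T\theta')=\tfrac18\big(e^{-\omega^2\|\theta-\theta'\|_2^2/2}+e^{-\omega^2\|\theta+\theta'\|_2^2/2}\big)\le\tfrac14e^{-\omega^2\rho^2/2}.
\label{eq:corr}
\end{align}
In particular, $\E h^2(x^T\theta)\ge1/8$.

\medskip\noindent{\it Step 1: location of the posterior draw.}
Let $\mathcal E$ hold and $\theta'\notin\mathcal N$. Then $\rho\ge1/(128\omega)$, and the larger of $\|\theta\pm\theta'\|_2$ is at least $1/2$. By \eqref{eq:corr}, $\E\{h(x^T\theta)-h(x^T\theta')\}^2$ exceeds a positive absolute constant for large $\omega$. The Hellinger affinity of one observation under $\theta$ and $\theta'$ is therefore at most $e^{-c_0}$, where $c_0\in(0,1)$ does not depend on $\omega$. Put $\gamma=c_0/4$, and consider only
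\[
\lambda p\le j\le4\lambda p/c_0 .
\]

The function $s\mapsto\log\{1+vh(s)\}$ is $\omega$-Lipschitz. If $\|X\|_\spn\le3\sqrt j$, then $\log\Lambda$ differs from $\log\Lambda(\theta)$ by at most $3j/\lambda\le12p/c_0$ on the ball of radius $1/(\omega\lambda)$ about $\theta$. For large $\omega$, it follows that $q\ge e^{-(1+\gamma)\lambda p}\Lambda(\theta)$ with probability tending to one. By symmetry the same holds for $\theta'$. When both hold, $\Lambda(\theta)\Lambda(\theta')/q\le e^{(1+\gamma)\lambda p}\sqrt{\Lambda(\theta)\Lambda(\theta')}$. Hence, for sets $S(\theta)$ disjoint from $\mathcal N$,
\begin{align}
\PP(\theta'\in S(\theta))\le o(1)+e^{(1+\gamma)\lambda p-c_0j}\sup_\theta\pi(S(\theta)).
\label{eq:aff}
\end{align}
For $S=\{\rho\le\omega^{\gamma-1}\}\setminus\mathcal N$, the last term is at most $2e^{(1-c_0\lambda)p/2}$, which tends to zero.

For $S=\{\omega^{\gamma-1}<\rho\le1/4\}$ we use \eqref{eq:corr} directly. For large $\omega$,
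\[
\E\int_S\Lambda\,d\pi\le2(e/16)^{p/2}\exp\big(je^{-\omega^{2\gamma}/2}\big)\le e^{-p/2}.
\]
Since $q$ is the density of the data relative to a probability measure, $\PP(q\le e^{-p/4})\le e^{-p/4}$. So this set is negligible too. Finally, $\|\theta'\|_2\le2$ with probability tending to one. We have shown that
\begin{align}
\PP(\theta'\in\mathcal N\cup\mathcal F)\to1 .
\label{eq:gap}
\end{align}

If $j\ge3\lambda p/c_0$, then \eqref{eq:aff} with $S=\mathcal N^c$ gives $\PP(\theta'\in\mathcal N)\to1$. If $j\le2\lambda p$, we argue as in Lemma~\ref{lem:overlap} with $\Lambda\le(3/2)^j$. This gives $\PP(\theta'\in\mathcal N)\le o(1)+2(3/2)^{2\lambda p}(\sqrt e/\omega)^p$, which tends to zero for large $\omega$ because $2\log(3/2)<1$.

\medskip\noindent{\it Step 2: concentration of the log-odds.}
Define
\[
W_j=\log\int_{\mathcal N}\Lambda\,d\pi-\log\int_{\mathcal F}\Lambda\,d\pi .
\]
By rotation invariance, $\E(W_j\mid\theta)=w_j(r)$ for a function $w_j$ of $r=\|\theta\|_2$. Changing one observation changes $W_j$ by at most $2\log3$. The Efron--Stein inequality gives ${\rm Var}(W_j\mid\theta)=O(p)$. In this step the implied constants may depend on $\omega$.

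We claim that $w_j$ is $O(p)$-Lipschitz on $[1/2,2]$. Write $\theta=re_1$ and substitute $\theta'=rz$ in both integrals. The Jacobians cancel, and the domains become subsets of $\{\|z\|_2\le4\}$ that do not depend on $r$. For fixed data, therefore, $|\partial W_j/\partial r|=O(\sqrt j\|X\|_\spn+p)$, which has expectation $O(p)$. The law of the labels also depends on $r$. The derivative of $\PP(v_i=1\mid x_i)$ is at most $\omega|x_{i1}|$ in absolute value, and each label changes $W_j$ by at most $2\log3$. This contributes a further $O(j)$, and the claim follows. Since $\E(r-1)^2=O(1/p)$, we obtain
\begin{align}
\E\big[\{W_j-w_j(1)\}^2;\mathcal E\big]=O(p).
\label{eq:conc}
\end{align}

\medskip\noindent{\it Step 3: drift of the log-odds.}
Let $r=1$. Let $h_{\mathcal N}(x)$ and $h_{\mathcal F}(x)$ be the averages of $h(x^T\theta')$ under the posterior conditioned on $\mathcal N$ and on $\mathcal F$. For a new observation $(x,v)$,
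\[
w_{j+1}(1)-w_j(1)=\E\log\{1+vh_{\mathcal N}(x)\}-\E\log\{1+vh_{\mathcal F}(x)\}.
\]
By Pinsker's inequality, $\E\log\{1+vh(x^T\theta)\}\ge\E h^2(x^T\theta)/2\ge1/16$. Also $\E|h_{\mathcal N}(x)-h(x^T\theta)|\le1/128$. So the first term is at least $1/16-1/64$. By $\log(1+t)\le t$ and \eqref{eq:corr}, the second expectation is at most $e^{-\omega^2/128}$. For large $\omega$, we conclude that
\[
1/32\le w_{j+1}(1)-w_j(1)\le\log3 .
\]

\medskip\noindent{\it Step 4: conclusion.}
By \eqref{eq:gap}, $\PP(\theta'\in\mathcal N)=\E\{e^{W_j}/(1+e^{W_j})\}+o(1)$. The last paragraph of Step 1 and \eqref{eq:conc} show that $w_j(1)\le C_1\sqrt p$ at $j=\lfloor2\lambda p\rfloor$, and that $w_j(1)\ge-C_1\sqrt p$ at $j=\lceil3\lambda p/c_0\rceil$. By Step 3, there is a $j_0$ within $O(\sqrt p)$ of the interval between these two values such that $|w_{j_0}(1)|\le\log3$.

Fix $\delta\in(0,1/2)$ and put $j_\pm=j_0\pm\lceil C_2\sqrt p\rceil$. These lie in the range of Step 1. If $C_2$ is large enough, Step 3, \eqref{eq:conc} and Chebyshev's inequality give, for large $p$,
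\[
\PP(\mathcal E,\ \theta'\in\mathcal N)\ge1-\delta\ \text{ at }j_+,\qquad\PP(\mathcal E,\ \theta'\in\mathcal F)\ge1-\delta\ \text{ at }j_- .
\]
Now $R(j)=\frac12\E\|\theta\theta^T-\theta'\theta'^T\|_\F^2$. The squared norm lies between $\frac12\|\theta-\theta'\|_2^2\|\theta+\theta'\|_2^2$ and twice this quantity, and it has a bounded second moment. On $\mathcal E$, it is at least $2^{-11}$ for $\theta'\in\mathcal F$ and at most $\omega^{-2}$ for $\theta'\in\mathcal N$. Hence $R(j_-)\ge2^{-13}$ and $R(j_+)\le\omega^{-2}+C_3\sqrt\delta$, with $C_3$ absolute. Taking $\omega$ large and then $\delta$ small completes the proof.
\end{proof}

\end{document}
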